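\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,euscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\re}{Re}
\def\bC{\mathbb{C}}
\def\oC{\overline{\mathbb{C}}}
\def\bQ{\mathbb{Q}}
\def\cA{\EuScript{A}}
\def\cK{\EuScript{K}}
\def\cL{\EuScript{L}}
\def\cN{\EuScript{N}}
\def\cS{\EuScript{S}}
\def\cT{\EuScript{T}}
\def\e{\varepsilon}

\begin{document}

\title[Rigidity of the Lyapunov spectrum]{The Lyapunov spectrum\\ determines most rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inverse problem for the dimension spectrum of Lyapunov exponents of rational maps. With probability tending to one as the degree grows, a random rational map is determined by this spectrum, among all rational maps, up to M\"obius conjugacy and complex conjugation. This follows from an algebraic description of the maps that share their spectrum with a non-exceptional map whose maximal exponent is carried by finitely many cycles with irrational rotation. No hyperbolicity is assumed. The map is recovered from exponentially small terms of the pressure at low temperature.
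\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

We ask how much of a rational function $f\colon\oC\to\oC$ of degree $d\ge2$ can be recovered from the dimension spectrum of its Lyapunov exponents. The direct problem, to compute the spectrum from the map, was solved by Gelfert, Przytycki and Rams~\cite{GPR} for non-exceptional maps, and by the same authors with Rivera-Letelier~\cite{GPRR} in general. As in~\cite{GPRR}, let $J$ be the Julia set and let $\Sigma$ be the largest finite forward invariant subset of $J$ for which $f^{-1}(\Sigma)\setminus\Sigma$ consists of critical points. The map is \emph{exceptional} if $\Sigma\neq\emptyset$. Distances and derivatives on $\oC$ refer to the metric $|dz|/(1+|z|^2)$ unless stated otherwise.

\subsection{Main results}

For $\alpha>0$ let
\[
 \cL(\alpha)\eqdef\Big\{x\in J\colon \lim_{n\to\infty}\frac1n\log|(f^n)'(x)|=\alpha\Big\}.
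\]
The \emph{Lyapunov spectrum} of $f$ is the function $\alpha\mapsto\dim_{\rm H}\cL(\alpha)$, with the convention $\dim_{\rm H}\emptyset=-\infty$. For an invariant probability measure $\mu$ on $J$ put $\chi(\mu)\eqdef\int\log|f'|\,d\mu$, and let
\[
 \alpha^+\eqdef\sup_\mu\chi(\mu),\qquad
 P(t)=P_f(t)\eqdef\sup_\mu\big(h_\mu(f)-t\chi(\mu)\big).
\]
By~\cite{GPRR} the spectrum determines the pressure $P(t)$ for $t<0$; see Section~\ref{sec:final-1}.

The spectrum is unchanged if we conjugate $f$ by a M\"obius map, or replace $f$ by the map $\bar f$ with complex conjugate coefficients. We call $f$ \emph{spectrally rigid} if every rational map with the same Lyapunov spectrum is M\"obius conjugate to $f$ or to $\bar f$. The space $\Rat_d$ of rational maps of degree $d$ carries the Fubini--Study probability measure $m_d$. It is the law of
\begin{equation}\label{e.kostlan}
 f(z)=\Big[\sum_{k=0}^d\binom dk^{1/2}a_kz^k\Big],
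\end{equation}
where the $a_k$ are independent standard Gaussian vectors in $\bC^2$ and $[\,\cdot\,]$ is the projection from $\bC^2\setminus\{0\}$ to $\oC$.

\begin{theorem}\label{main1}
All maps in $\Rat_d$ are spectrally rigid, except for a set whose $m_d$-measure tends to $0$ as $d\to\infty$. Moreover, for every $d\ge4$ there is a nonempty open subset of $\Rat_d$ in which almost every map is spectrally rigid.
\end{theorem}

This is deduced from a statement about individual maps. We say that $f$ satisfies the \emph{Peierls condition} if there is a finite union $A$ of repelling cycles with the following property: for every neighborhood $U$ of $A$ there are $c,C>0$ such that
\begin{equation}\label{e.peierls}
 \log|(f^n)'(x)|\le n\alpha^++C-c\,\card\{0\le j<n\colon f^j(x)\notin U\}
\end{equation}
for all $x\in\oC$ and $n\ge1$. This condition concerns only the most expanding orbits, and it allows recurrent critical points and $J=\oC$. It can be read off the spectrum: by Proposition~\ref{p.peierls} it holds exactly when $P(t)$ approaches $-t\alpha^+$ exponentially fast as $t\to-\infty$.

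\begin{theorem}\label{main2}
Let $f$ be a non-exceptional rational map that satisfies the Peierls condition. Suppose that $\arg\lambda\notin\pi\bQ$ for the multiplier $\lambda$ of every cycle of $f$ with exponent $\alpha^+$. Let $g$ be any rational map of degree at least $2$ with the same Lyapunov spectrum as $f$, or merely with $P_g(t)=P_f(t)$ for all sufficiently negative $t$. Then, possibly after replacing $g$ by $\bar g$, there are $n\ge1$ and non-constant rational maps $h$, $X$, $Y$ such that
\begin{equation}\label{e.semi}
 X\circ h=f^n\circ X\quad\text{ and }\quad Y\circ h=g^n\circ Y.
\end{equation}
Conversely, if $g$ is non-exceptional and \eqref{e.semi} holds, then $P_g=P_f$ and the two spectra agree.
\end{theorem}

For $d\ge4$ it follows that almost every map in $\Rat_d$ that satisfies the Peierls condition is spectrally rigid (Proposition~\ref{p.generic}). We do not prove that this condition holds almost everywhere in a fixed degree. That is a problem of typical periodic optimization in a finite-dimensional family; compare~\cite{Co} for Lipschitz potentials and~\cite{BHLS} for hyperbolic rational maps. Nor do we treat maps $f$ for which a maximizing cycle has a real multiplier.

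Whether a multifractal spectrum determines the system is the problem of \emph{multifractal rigidity}, posed by Barreira, Pesin and Schmeling~\cite{BPS}. The results we know of concern piecewise linear maps or locally constant potentials, where the pressure comes from a finite matrix~\cite{BPS,MT,PW}, and even there rigidity can fail~\cite{BS}. For rational maps, the work of Zdunik~\cite{Zd} identifies the maps with degenerate spectrum. Outside the flexible Latt\`es family, a map is determined up to finitely many choices by the multipliers of all its cycles (McMullen~\cite{Mc}), and even by their moduli (Ji and Xie~\cite{JX1}). A generic map is determined by its multipliers~\cite{JX2}. See also~\cite{JXZ} for a rigidity theorem for Lyapunov exponents of polynomials. In Theorems~\ref{main1} and~\ref{main2} the datum is a single real function, and no list of cycles is given.

The proof examines the expansion of $P(-s)-s\alpha^+$ in exponentials $e^{-\gamma s}$ as $s\to\infty$. The first exponent $\beta$ is the mean cost of the cheapest loop of excursions away from the maximizing cycles, as is known for subshifts~\cite{BLL,LM}. We go further, up to the first accumulation point of the exponents, which is $2\beta$. The exponents just below $2\beta$ come from two excursions separated by a long stay near a maximizing cycle. They sample the derivative of an excursion, in linearizing coordinates, along a spiral. The samples determine the excursion up to an affine map, and this suffices for~\eqref{e.semi}.

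Several ingredients are borrowed. The Aubry set comes from ergodic optimization~\cite{CLT}. The algebraic study of Perron roots at low temperature appears in~\cite{MT,Br}. Homoclinic orbits were used for rigidity of rational maps in~\cite{JX1}. Passing from a local conjugacy to a pair of semiconjugacies follows the idea of Inou~\cite{In}, and the step from \eqref{e.semi} to a conjugacy rests on theorems of Pakovich~\cite{Pa}.

Here is the plan of the paper. In Section~\ref{sec:peierls} we characterize the Peierls condition by the pressure, which lets us transfer it from $f$ to $g$. In Section~\ref{sec:low} we obtain the low temperature expansion. In Section~\ref{sec:poincare} we show how its exponents lead to semiconjugacies. In Section~\ref{sec:random} we verify the Peierls condition for random maps. The theorems are proved in Section~\ref{sec:final}.

\section{The maximal exponent and the Peierls condition}\label{sec:peierls}

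In this section $f$ is an arbitrary rational map of degree $d\ge2$. Write $\chi\eqdef\alpha^+>0$ and
\[
 R(s)\eqdef P(-s)-s\chi\ge0,\qquad
 E_n(x)\eqdef n\chi-\log|(f^n)'(x)|\in(-\infty,\infty].
\]
We call $E_n(y_n)$ the \emph{energy} of the backward orbit $y_0,\dots,y_n$, where $f(y_{j+1})=y_j$. Energy is additive under concatenation. For each $x\in\oC$ fix a rotation $\iota_x$ of the sphere with $\iota_x(0)=x$.

We use two known facts. For $s,\zeta>0$ let
\[
 Z(z)\eqdef\sum_{n\ge0}\zeta^{-n}\sum_{y\in f^{-n}(z)}e^{-sE_n(y)} .
\]
The tree pressure equals $P$ at every point of $\oC$ outside a set of Hausdorff dimension zero, see \cite{PRS} and~\cite[Section~3]{GPRR}. Hence:
\begin{itemize}
\item[(A)] If $Z<\infty$ on a nonempty open set, then $\log\zeta\ge R(s)$. If $Z=\infty$ on a nonempty open set, then $\log\zeta\le R(s)$.
\end{itemize}
The second fact is contained in~\cite[Lemma~4]{GPRR}.
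\begin{itemize}
\item[(B)] If $x\in J\setminus\Sigma$ and $D$ is an open set meeting $J$, then there are $i,j\ge0$ and $y\in D$ with $f^j(y)=f^i(x)$ and $(f^j)'(y)\ne0$.
\end{itemize}

\begin{lemma}\label{l.bound}
There is $C_0>0$ such that $E_n(x)\ge-C_0$ for all $x\in\oC$ and $n\ge0$.
\end{lemma}

\begin{proof}
Each cycle in $\Sigma$ is neutral, or repelling with exponent at most $\chi$. So there are an open neighborhood $V$ of $\Sigma$ and $C_1>0$ such that orbit segments in $V$ have energy at least $-C_1$. Let $b_n\eqdef\max_{x\notin V}e^{-E_n(x)}$. Cutting an orbit at its first point outside $V$ gives $e^{-E_n}\le e^{C_1}\max_{m\le n}b_m$ on $\oC$. It suffices to show that $(b_n)$ is bounded.

If it is not, take a sequence of $n$ with $b_n=\max_{m\le n}b_m\to\infty$, and points $x_n\notin V$ where $b_n$ is attained. We may assume $x_n\to x\notin\Sigma$. The maps $z\mapsto f^n\big(\iota_{x_n}(z/|(f^n)'(x_n)|)\big)$ have spherical derivative at most $e^{C_1}$ on $\bC$, and equal to $1$ at $0$. A subsequence converges to a non-constant meromorphic function, which takes a value in $J$ at some non-critical point. Thus there are a disc $D$ centered on $J$ and inverse branches $\psi_n$ of $f^n$ on $D$ such that $\psi_n\to x$ uniformly and $e^{-E_n}\ge cb_n$ on $\psi_n(D)$. In particular $x\in J$.

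Take $i,j,y$ from (B), and let $\tau$ be the local inverse of $f^j$ sending $f^i(x)$ to $y$. For large $n$ the inverse branch $\tau\circ f^i\circ\psi_n$ of $f^{n-i+j}$ maps $D$ into a compact subset of $D$. At its fixed point $|(f^{n-i+j})'|\ge c'b_ne^{n\chi}$. For large $n$ this is a cycle of exponent greater than $\chi$, a contradiction.
\end{proof}

\begin{lemma}\label{l.branch}
For all $B,\eta>0$ there is $r(B,\eta)>0$ with the following property. If $E_n(x)\le B$, then the inverse branch $\psi$ of $f^n$ sending $f^n(x)$ to $x$ extends to the ball of radius $r(B,\eta)$ about $f^n(x)$, and $|E_n\circ\psi-E_n(x)|\le\eta$ there. In particular $|\psi'|\le e^{B+\eta-n\chi}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.bound} the maps $z\mapsto f^n(\iota_x(e^{-n\chi}z))$ form a normal family on $\bC$. Those with $E_n(x)\le B$ have derivative at least $e^{-B}$ at $0$. So on a fixed small disc they are univalent with distortion close to $1$, and the image of that disc contains a ball of fixed radius about $f^n(x)$.
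\end{proof}

The \emph{Aubry set} $\cA$ is the set of points $x$ such that for every $\e>0$ there are $y$ and $n\ge1$ with $y,f^n(y)\in B(x,\e)$ and $E_n(y)<\e$. It is compact.

\begin{lemma}\label{l.aubry}
In this definition $n$ can be taken arbitrarily large. We have $f(\cA)=\cA$, and $E_m\le C_0$ on $\cA$ for all $m$. For every neighborhood $U$ of $\cA$ there are $c,C>0$ such that \eqref{e.peierls} holds. In particular $\cA\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $x\in\cA$. Take $y_k\to x$ with $f^{n_k}(y_k)\to x$ and $\limsup E_{n_k}(y_k)\le0$. If $n_k=n$ infinitely often, then $f^n(x)=x$ and $E_n(x)\le0$, and we can use $y_k=x$, $n_k=kn$ instead. So we may assume $n_k\to\infty$. By Lemma~\ref{l.bound} every subsegment of these orbit segments has energy at most $C_0+o(1)$. Hence $E_m(x)\le C_0$. In particular $x$ is not critical, and the segments of length $n_k$ starting at $f(y_k)$ show that $f(x)\in\cA$. Likewise, an accumulation point $x'$ of $f^{n_k-1}(y_k)$ is a non-critical preimage of $x$. The segments of length $n_k$ starting at the preimage of $y_k$ near $x'$ show that $x'\in\cA$.

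Given $U$, there are $\e>0$ and a cover of $\oC\setminus U$ by finitely many balls, say $K$, such that every orbit segment from one of these balls back to the same ball has energy at least $\e$. A segment with $N$ points outside $U$ visits some ball at least $N/K$ times. Its energy is therefore at least $\e(N/K-1)-2C_0$.
\end{proof}

The next lemma shows that a cheap detour from a minimal subset of $\cA$ forces $R$ to decay slowly.

\begin{lemma}\label{l.loop}
Let $Y\subset\cA$ be a minimal set, $y\in Y$, $\eta>0$, and $D=B(y,r)$ with $2r\le r(C_0,\eta)$. Let $\psi$ be an inverse branch of $f^m$ that maps $D$ into a compact subset of $D$, with $E_m\le E$ on $\psi(D)$. If the fixed point of $\psi$ is not in $Y$, then $R(s)\ge c\,e^{-(E+\eta)s}$ for some $c>0$ and all large $s$.
\end{lemma}

\begin{proof}
Choose $k$ with $\psi^k(D)\cap Y=\emptyset$, and $L\ge km$ with $e^{C_0+\eta-L\chi}<1/4$. Let $(y_j)_{j\ge0}$ be a backward orbit of $y$ in $Y$. By minimality there are $L'$ and times $0=j_0<j_1<\cdots$ with $L\le j_{i+1}-j_i\le L'$ and $y_{j_i}\in B(y,r/2)$. By Lemma~\ref{l.branch}, the inverse branch $\sigma_i$ following this orbit from $y_{j_i}$ to $y_{j_{i+1}}$ maps $D$ into $D$. For $z\in D$ and $\omega\in\{0,1\}^K$ consider the backward orbit of $z$ given by
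\[
 \sigma_{K-1}\circ\psi^{\omega_{K-1}}\circ\cdots\circ\sigma_0\circ\psi^{\omega_0}.
\]

Distinct words give distinct backward orbits. Suppose not, and let $i$ be the first place where the two words differ. Then $\sigma_i\circ\psi$ and $\sigma_i$ agree in their first $L$ steps at one point, hence on all of $D$. By induction the first $km$ steps of $\sigma_i$ are those of $\psi^k$. This gives $\psi^k(y_{j_i})\in Y$, contrary to the choice of $k$.

If $\omega$ has $q$ ones, the orbit has length at most $KL'+qm$. Applying Lemma~\ref{l.branch} to each maximal block of consecutive $\sigma_i$, we see that its energy is at most $C_0+(q+1)\eta+qE$. So for $\zeta\ge1$,
\[
 Z(z)\ge e^{-(C_0+\eta)s}\,\zeta^{-KL'}\big(1+\zeta^{-m}e^{-(E+\eta)s}\big)^K .
\]
Note that $E\ge0$, since $\psi$ has a fixed point. If $\log\zeta=c\,e^{-(E+\eta)s}$ with $c$ small, the right side tends to infinity with $K$. Now apply (A).
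\end{proof}

\begin{proposition}\label{p.peierls}
The following properties are equivalent.
\begin{enumerate}
\item[1.] $R(s)=O(e^{-cs})$ as $s\to\infty$, for some $c>0$.
\item[2.] The Aubry set is finite.
\item[3.] The map $f$ satisfies the Peierls condition.
\end{enumerate}
In this case $\cA$ is a union of cycles of exponent $\chi$. If in addition $f$ is non-exceptional, then there are $\beta_2\ge\beta_1>0$ with
\begin{equation}\label{e.gap}
 e^{-\beta_2s}\le R(s)\le e^{-\beta_1s}\quad\text{ for all large }s.
\end{equation}
\end{proposition}

\begin{proof}
Assume 1. Let $Y\subset\cA$ be minimal and suppose that $y\in Y$ is not isolated in $\cA$. Fix $\eta<c/3$ and a small disc $D=B(y,r)$. By Lemmas~\ref{l.branch} and~\ref{l.aubry}, for every $x\in\cA\cap D$ there are inverse branches of energy at most $2\eta$ that map $D$ into arbitrarily small neighborhoods of $x$. We can choose one whose fixed point is not in $Y$. Indeed, if $Y$ is infinite it contains no periodic point, and if $Y$ is finite we take $x\notin Y$. Lemma~\ref{l.loop} gives $R(s)\ge c'e^{-3\eta s}$, a contradiction.

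So every minimal subset of $\cA$ is a cycle of isolated points of $\cA$. Each $x\in\cA$ has a backward orbit in $\cA$. This orbit accumulates on such a cycle, hence meets it, and so $x$ belongs to the cycle. Thus $\cA$ is discrete, which gives 2.

If 2 holds, then by Lemmas~\ref{l.bound} and~\ref{l.aubry} the set $\cA$ is a union of cycles of exponent $\chi$, and 3 holds with $A=\cA$.

Assume 3 and choose $U$ on which $f$ is injective. Each point has at most one preimage in $U$, so $\sum_{y\in f^{-n}(z)}e^{-sE_n(y)}\le e^{Cs}(1+de^{-cs})^n$. This gives 1.

Finally let $f$ be non-exceptional, $Y\subset\cA$ a cycle, and $D$ a small disc about $y\in Y$. By (B) there is a local inverse $\tau$ of an iterate of $f$ sending $y$ to a point of $D\setminus Y$. Let $\phi$ be the inverse branch that goes once around $Y$ and fixes $y$. Lemma~\ref{l.loop} applies to $\tau\circ\phi^k$ for large $k$ and gives the lower bound in~\eqref{e.gap}.
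\end{proof}

\section{Pressure at low temperature}\label{sec:low}

We say that a function $y(s)$ has an \emph{expansion below} $b\le\infty$ if for every $b'<b$ it differs from some finite sum $\sum a_\gamma e^{-\gamma s}$ by $O(e^{-b's})$ as $s\to\infty$. The coefficients $a_\gamma$ with $\gamma<b$ are then determined by $y$. The numbers $\gamma<b$ with $a_\gamma\ne0$ are the \emph{exponents} of the expansion.

A \emph{Poincar\'e function} of $f$ with multiplier $\lambda$, $|\lambda|>1$, is a meromorphic function $\Phi$ on $\bC$ that is injective near $0$ and satisfies $\Phi(\lambda z)=f(\Phi(z))$. There is one at every repelling fixed point $\Phi(0)$. A \emph{transition} from a Poincar\'e function $\Phi_1$ to a Poincar\'e function $\Phi_2$ is a holomorphic germ $u$ at $0$ with
\[
 \Phi_2\circ u=\Phi_1\quad\text{ and }\quad u(0)\ne0 .
\]
Necessarily $u'(0)\ne0$. In the next proposition $f$ may be exceptional, because we will also apply it to the unknown map $g$.

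\begin{proposition}\label{p.expansion}
Suppose that \eqref{e.gap} holds and that $\cA$ consists of fixed points. Then $R(s)\asymp e^{-\beta s}$ for some $\beta>0$, and $R$ has an expansion below $2\beta$. Its set of exponents differs by a finite set from
\[
 \{2\beta+\delta_{e,n}\colon e\in\Pi,\ n\ge0,\ \delta_{e,n}<0\},
 \qquad
 \delta_{e,n}=\log\Big|\frac{u_e'(z_e\lambda_e^{-n})}{u_e'(0)}\Big| .
\]
Here $\Pi$ is a nonempty finite set, each $u_e$ is a transition between two Poincar\'e functions at points of $\cA$, the number $\lambda_e$ is the multiplier of the first of them, and $z_e\ne0$.
\end{proposition}

We first reduce the problem to a finite matrix. Let $\cA=\{p_1,\dots,p_k\}$, with multipliers $\lambda_i$ and Poincar\'e functions $\Phi_i$. We use $\Phi_i^{-1}$ as a coordinate near $p_i$. We also replace the spherical metric by a smooth conformal metric that is Euclidean in these coordinates near $\cA$. This changes $E_n$ by the coboundary of a continuous function, so the results of Section~\ref{sec:peierls} remain valid with other constants. The \emph{local step} $z\mapsto z/\lambda_i$ now has energy zero.

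Call $p_i$ \emph{free} if $p_i\notin\Sigma$. If $p_i$ and $p_j$ are free, then by (B) there is a non-critical backward orbit that starts at $p_i$, never meets $\cA$ again, and ends with local steps converging to $p_j$. Fix one for each pair $(i,j)$, and let $B_0\ge0$ bound the energies of all their initial segments. Put
\[
 \eta\eqdef\beta_1/10,\qquad B\eqdef2(C_0+B_0+3\beta_2).
\]
For small $r>0$ let $D_i$ be the disc $\{|z|<2r\}$ at $p_i$, and let $U$ be the union of the discs $\{|z|<r\}$. A \emph{passage} from $p_i$ to $p_j$ is a backward orbit $p_i=y_0,\dots,y_n$ with $y_1\ne p_i$, whose initial segments all have energy at most $B$, and such that $y_1,\dots,y_{n-1}\notin U$ and $y_n\in U\cap D_j$. By \eqref{e.peierls} there are finitely many passages. Since $y_n\ne p_j$, their lengths tend to infinity as $r\to0$. So we can fix $r\le r(B,\eta)/4$ small enough that the following hold.
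\begin{itemize}
\item A passage $b$ from $p_i$ to $p_j$, of length $n_b$, extends to an inverse branch $u_b$ on $\{|z|<4r\}$. In the coordinates $|u_b'|\le1/2$, so $u_b(D_i)\subset D_j$. Its energy $E_b(z)=n_b\chi+\log|u_b'(z)|$ satisfies $|E_b(z)-E_b(0)|\le\eta$.
\item From any free point to any free point there is a passage of energy at most $B_0$.
\item No passage starts at a point of $\Sigma$. Indeed, such a backward orbit would stay in $\Sigma$, and $U\cap\Sigma\subset\cA$.
\end{itemize}
Put $z_b\eqdef u_b(0)\ne0$ and $w_b\eqdef e^{-sE_b(0)}$. Note that $\lambda_j^{n_b}u_b$ is a transition from $\Phi_i$ to $\Phi_j$.

Call a passage free if it joins two free points. Let $\Gamma$ be the set of pairs $e=(a,b)$ of free passages such that $b$ starts at the point $p_i$ where $a$ ends. For such a pair let
\[
 \delta_{e,n}\eqdef E_b(z_a\lambda_i^{-n})-E_b(0),\qquad
 \Theta_e(s)\eqdef\sum_{n\ge0}\big(e^{-s\delta_{e,n}}-1\big).
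\]
Since $|\delta_{e,n}|\le\min\{\eta,Ce^{-n\chi}\}$, we have $|\Theta_e|\le e^{2\eta s}$ for large $s$. We regard a family of numbers indexed by $\Gamma$ as a square matrix indexed by the free passages, with all other entries zero. We denote the spectral radius by $\rho$.

\begin{lemma}\label{l.matrix}
The set $\Gamma$ is nonempty, and $\xi=e^{R(s)}-1$ satisfies
\[
 \xi=(1+O(\xi))\,\rho\Big(\big(w_b\,e^{\xi\Theta_e}\big)_{e=(a,b)\in\Gamma}\Big)\quad\text{ as }s\to\infty.
\]
\end{lemma}

\begin{proof}
At first let $\xi$ be any number in $[\frac12e^{-\beta_2s},2e^{-\beta_1s}]$. All estimates below are uniform in $\xi$ and hold for large $s$. Put $\zeta\eqdef1+\xi$ and $\kappa\eqdef\xi e^{2\eta s}$, so that $\kappa^2=o(\xi)$.

\smallskip\noindent
\textbf{1) Cutting backward orbits.} A backward orbit of $z\in D_i$ begins with $n\ge0$ local steps. Suppose it then leaves $z'=z\lambda_i^{-n}$ by a non-local step. If it follows a branch $u_b$ from $z'$, we cut it at the end of $u_b$. Otherwise let $m$ be the first time, counted from $z'$, at which the energy exceeds $B-\eta$. We cut at the first time $\ge m$ at which the orbit is in $U$, and call the piece \emph{expensive}.

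In the second case $m$ is bounded independently of $s$. Indeed, by Lemma~\ref{l.branch} the first $m-1$ steps extend to branches on $D_i$. These send $p_i$ to a backward orbit whose initial segments have energy at most $B$. That orbit avoids $U$, since otherwise it would begin with a passage. So \eqref{e.peierls} bounds its length. Hence an expensive piece has a bounded number of points in $U$ after $z'$. If it has $l$ steps after $z'$, its energy is at least $\max\{B-\eta-C_0,\,cl-C\}$. Summing over $n$, over $l$ and over at most $d^l$ pieces, we find that the expensive pieces starting at $z$ have total weight in $Z$
\begin{equation}\label{e.expensive}
 O\big(\xi^{-1}e^{(C_0+\eta-B)s}\big).
\end{equation}
In the same way, the orbits that end before being cut have finite total weight, at most $K=K(s,\xi)$.

For a function $H$ on $\bigcup D_i$ and $z\in D_i$ define
\[
 \cT H(z)\eqdef\sum_b\sum_{n\ge0}\zeta^{-n-n_b}e^{-sE_b(z\lambda_i^{-n})}H\big(u_b(z\lambda_i^{-n})\big),
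\]
where $b$ runs over the free passages starting at $p_i$. Let $\cS$ be the analogous operator for the remaining pieces, namely the expensive ones and those following a passage to a point of $\Sigma$. Let $Z_N$ be the part of $Z$ coming from orbits of length at most $N$. No passage is an initial segment of another. Therefore, on $\bigcup D_i$,
\begin{equation}\label{e.renewal}
 Z\ge\sum_{m\ge0}\cT^m1\quad\text{ and }\quad Z_N\le K+(\cT+\cS)Z_{N-1}.
\end{equation}
If no point were free, there would be no passages, and $Z$ would be bounded by \eqref{e.expensive} and~\eqref{e.renewal}. For $\xi=\frac12e^{-\beta_2s}$ this contradicts (A) and~\eqref{e.gap}. So $\Gamma\ne\emptyset$.

\smallskip\noindent
\textbf{2) An approximate eigenfunction.} For a free passage $b$ starting at $p_i$ let $K_b(z)\eqdef\sum_{n\ge0}\zeta^{-n-n_b}e^{-sE_b(z\lambda_i^{-n})}$. Then $K_b(0)=w_b\zeta^{1-n_b}/\xi$, and for $z,z'\in D_i$
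\begin{equation}\label{e.lip}
 |K_b(z)-K_b(z')|\le Cse^{\eta s}w_b|z-z'|\le\kappa K_b(0)|z-z'| .
\end{equation}
The matrix $(K_b(z_a))_{(a,b)\in\Gamma}$ is irreducible. Let $\rho_\xi$ be its Perron root and $(v_b)$ a positive right eigenvector. On the disc of a free point $p_i$ put $H\eqdef\sum_bK_bv_b$, summing over the free passages starting at $p_i$. Then $H(z_b)=\rho_\xi v_b$. By~\eqref{e.lip},
\[
 H\big(u_b(z\lambda_i^{-n})\big)=\rho_\xi v_b\big(1+O(\kappa e^{-n\chi})\big).
\]
Since $\sum_bw_bv_b=O(\xi H(z))$, it follows that on the discs of free points
\begin{equation}\label{e.eigen}
 \cT H=\rho_\xi H+O\Big(\rho_\xi\kappa e^{\eta s}\sum_bw_bv_b\Big)=\rho_\xi H\,\big(1+O(\kappa^2)\big).
\end{equation}

\smallskip\noindent
\textbf{3) Comparison with the pressure.} If $\rho_\xi\ge1+\xi$, then $\cT H\ge H$ by~\eqref{e.eigen}. So $Z=\infty$ on the discs of free points, and $\log\zeta\le R(s)$.

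Suppose now $\rho_\xi\le1-\xi$, and normalize $v$ so that the largest value of $H$ at a free point is $1$. If $b$ is a free passage from $p_i$ to $p_j$ of energy at most $B_0$, then $H(p_i)\ge w_bH(z_b)\ge\frac12e^{-B_0s}H(p_j)$. Hence $\frac14e^{-B_0s}\le H\le2$ on the discs of free points. On the other discs put $H\eqdef e^{-Bs/2}$. Passages to points of $\Sigma$ contribute $O(\xi^{-1}e^{(C_0-B/2)s})$ to $\cS H$, and only on the discs of free points. Together with \eqref{e.expensive} and the choice of $B$, this gives $\cS H=o(\xi)H$ on all discs. So $(\cT+\cS)H\le(1-\xi/2)H$. By \eqref{e.renewal} the function $Z$ is bounded on the discs, and $\log\zeta\ge R(s)$.

Since $\rho_\xi$ is continuous in $\xi$, these two implications show that $|\rho_\xi-1|\le\xi$ for $\xi=e^{R(s)}-1$. Finally, using $|1-\zeta^{-n}|\le n\xi$, we have
\[
 \xi K_b(z_a)=w_b\zeta^{-n_b}\Big(\zeta+\xi\sum_{n\ge0}\zeta^{-n}\big(e^{-s\delta_{e,n}}-1\big)\Big)=w_be^{\xi\Theta_e}(1+O(\xi)).
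\]
The lemma follows, because $\rho$ is monotone in the entries.
\end{proof}

Let $\cK$ be the ring of continuous functions, defined for large $s$, that have an expansion below $\infty$. An element with at least one exponent is invertible in $\cK$. If all exponents of $y\in\cK$ are positive, then $e^y\in\cK$. The spectral radius of a non-negative matrix with entries in $\cK$ also lies in $\cK$. To see this, recall that by the Newton--Puiseux method the complex series $\sum a_\gamma T^\gamma$ with finitely many real exponents below each level form an algebraically closed field. So for each $b$, every eigenvalue is within $O(e^{-bs})$ of a truncation of one of the formal roots of the characteristic polynomial. The spectral radius is an eigenvalue and is continuous in $s$, so it stays with one of these roots.

\begin{proof}[Proof of Proposition~\ref{p.expansion}]
Let $R_0\eqdef\rho((w_b)_{(a,b)\in\Gamma})\in\cK$. By Lemma~\ref{l.matrix}, $\xi=R_0(1+O(\kappa))$. So $R_0$ has a smallest exponent $\beta\in[\beta_1,\beta_2]$, and $R\asymp e^{-\beta s}$. Also $\xi\Theta_e=R_0\Theta_e+O(\kappa^2)$. Hence
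\[
 R=\rho(M)+O(e^{-2\beta s}),\qquad M_e\eqdef w_b\,e^{R_0\Theta_e}.
\]
Let $\theta_e$ be the part of the series $\Theta_e$ with $n\ge N$. For any $\e>0$ we have $\theta_e=O(e^{\e s})$ if $N$ is large, and $M_ee^{-R_0\theta_e}\in\cK$.

For $\Gamma'\subset\Gamma$ let $\rho_{\Gamma'}$ be the spectral radius of $M$ with the entries outside $\Gamma'$ replaced by zero. Removing the factors $e^{R_0\theta_e}$ changes $\rho_{\Gamma'}$ by $O(e^{-(2\beta-\e)s})$. So every $\rho_{\Gamma'}$ has an expansion below $2\beta$, and so does $R$.

To find the exponents we linearize in $\theta$. The Perron root of $M$ may be nearly multiple, so we first discard the entries that do not matter. Choose a minimal set $\Gamma'$ for which $\rho_{\Gamma'}$ and $R$ have the same expansion below $2\beta$. Then there is $\sigma\in(0,\beta)$ such that for large $s$
\[
 \rho_{\Gamma''}\le(1-2\gamma)\rho_{\Gamma'}\quad\text{ for all }\Gamma''\subsetneq\Gamma',
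 \qquad\text{where }\gamma\eqdef e^{-(\beta-\sigma)s}.
\]
Fix $\e\eqdef\sigma/3$ and a corresponding $N$. For $t\in[0,1]$ let $M(t)$ be the matrix with entries $M_ee^{(t-1)R_0\theta_e}$, $e\in\Gamma'$, and put $Q\eqdef M(t)/\rho(M(t))$. As $R_0\theta_e=o(\gamma)$, deleting any edge of $\Gamma'$ from $Q$ leaves a matrix of spectral radius at most $1-\gamma$.

For a simple cycle $C$ in the graph with edge set $\Gamma'$, let $Q(C)$ be the product of the entries along $C$. Let $Q^C$ be the matrix obtained by deleting the vertices of $C$. Expanding the determinant in disjoint cycles gives
\[
 -Q_e\frac{\partial}{\partial Q_e}\det(I-Q)=J_e\eqdef\sum_{C\ni e}Q(C)\det(I-Q^C).
\]
Every term is positive, because
\[
 \det(I-Q^C)=\exp\Big(-\sum_{n\ge1}\frac1n\operatorname{tr}\,(Q^C)^n\Big),
 \qquad 0\le\operatorname{tr}\,(Q^C)^n\le C'(1-\gamma)^n .
\]
So the Perron root is simple, and differentiating $\det(I-Q)=0$ gives
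\[
 \frac d{dt}\log\rho(M(t))=R_0\sum_{e\in\Gamma'}\pi_e(t)\theta_e,\qquad
 \pi_e\eqdef J_e\Big/\sum_{e'\in\Gamma'}J_{e'} .
\]
The entries of $Q$ have logarithmic $t$-derivatives $O(R_0e^{\e s})$. By the trace formula, the terms of $J_e$ have logarithmic derivatives $O(R_0e^{\e s}/\gamma)=O(e^{-2\e s})$. Thus $\pi_e(t)=\pi_e(0)(1+O(e^{-2\e s}))$. Integrating in $t$, we get
\begin{equation}\label{e.linear}
 \rho_{\Gamma'}=\rho(M(0))+\sum_{e\in\Gamma'}q_e\theta_e+O(e^{-2\beta s}),
 \qquad q_e\eqdef\rho(M(0))R_0\pi_e(0).
\end{equation}

At $t=0$ the functions $\rho(M(0))$ and $J_e$ lie in $\cK$, and $\sum J_e$ is bounded below by an exponential. So $q_e\in\cK$. Moreover $q_e\ge0$ and $\sum q_e\asymp e^{-2\beta s}$. Hence $q_e=\bar q_ee^{-2\beta s}+q_e'$, where the constants $\bar q_e\ge0$ are not all zero and all exponents of $q_e'\in\cK$ exceed $2\beta$.

The function $\theta_e$ has an expansion below $0$. Its exponents are the negative numbers $\delta_{e,n}$ with $n\ge N$, and its coefficients are positive. So in \eqref{e.linear} the terms $\rho(M(0))$ and $q_e'\theta_e$ contribute finitely many exponents below $2\beta$, and there is no cancellation among the terms $\bar q_ee^{-2\beta s}\theta_e$. The proposition follows with $\Pi\eqdef\{e\in\Gamma'\colon\bar q_e>0\}$.
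\end{proof}

\section{Poincar\'e functions and semiconjugacies}\label{sec:poincare}

The exponents in Proposition~\ref{p.expansion} come as an unordered set. We first show that this set determines a holomorphic germ, up to simple substitutions. For a germ $G$ write $\overline G(z)\eqdef\overline{G(\bar z)}$.

\begin{lemma}\label{l.match}
Let $G$ and $G_e$, with $e$ in a finite set, be holomorphic germs that vanish at $0$ but not identically. Let $|\mu_e|=|\lambda|>1$ and $\arg\lambda\notin\pi\bQ$. Suppose that for all large $n$ with $\re G(\lambda^{-n})<0$, this number equals $\re G_e(\mu_e^{-m})$ for some $e$ and $m\ge0$. Then for some $e$, possibly after replacing $(G_e,\mu_e)$ by $(\overline G_e,\bar\mu_e)$, there are $N\ge1$, coprime $k,l\ge1$ and $z_0,w_0\ne0$ such that
\[
 \lambda^N=\mu_e^N\quad\text{ and }\quad G(z_0z^l)=G_e(w_0z^k)\ \text{ near }z=0 .
\]
\end{lemma}

\begin{proof}
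Call a set of integers \emph{large} if it has positive upper density. Write $G(z)=az^p+\cdots$ with $a\ne0$, and $\delta_n\eqdef\re G(\lambda^{-n})$. Then
\[
 |\lambda|^{pn}\delta_n=\re\big(ae^{-ipn\arg\lambda}\big)+o(1).
\]
By equidistribution there are an index $e$ and a large set $T$ on which $|\lambda|^{pn}\delta_n\le-|a|/2$ and $\delta_n=\re G_e(\mu^{-m(n)})$, where $\mu\eqdef\mu_e$. Write $G_e(z)=bz^q+\cdots$ with $b\ne0$. On $T$ we have $m(n)\to\infty$ and $m(n)\le pn+C$, and the map $n\mapsto m(n)$ has fibers of bounded size.

Suppose $\arg\mu\in\pi\bQ$. On each residue class modulo a suitable integer, $\re G_e(\mu^{-m})$ is then either zero or asymptotic to a constant times $|\lambda|^{-q'm}$ with $q'$ an integer. So $|\lambda|^{pn}\delta_n$ has finitely many accumulation points along $T$. This contradicts equidistribution. Hence $\arg\mu\notin\pi\bQ$.

The set of $m$ with $|\re(be^{-iqm\arg\mu})|<\e$ therefore has density $O(\e)$. Removing from $T$ the corresponding $n$, for small $\e$, leaves a large set on which $qm(n)-pn$ is bounded. We may assume it is constant. Let $k/l=p/q$ in lowest terms. Then $(n,m(n))=(n_0+lj,m_0+kj)$ with $j$ in a large set $T'$. The germs $H_1(z)\eqdef G(\lambda^{-n_0}z^l)$ and $H_2(z)\eqdef G_e(\mu^{-m_0}z^k)$ vanish to the same order $\nu=pl$, and
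\begin{equation}\label{e.match}
 \re H_1(\lambda^{-j})=\re H_2(\mu^{-j})\quad\text{ for }j\in T'.
\end{equation}

Let $a_1,a_2$ be their leading coefficients, and put $\omega_1\eqdef(\lambda/|\lambda|)^{-\nu}$ and $\omega_2\eqdef(\mu/|\mu|)^{-\nu}$. Then $\re(a_1\omega_1^j-a_2\omega_2^j)\to0$ along $T'$. The sequence $(\omega_1^j,\omega_2^j)$ is equidistributed in a closed subgroup of the torus. So the real analytic function $\re(a_1x_1-a_2x_2)$ vanishes on a set of positive measure in this subgroup, hence on one of its components. Thus $\re(a_1\omega_1^j)=\re(a_2\omega_2^j)$ on an arithmetic progression, say of step $N'$. By linear independence of characters, $\omega_2^{N'}=\omega_1^{\pm N'}$. After conjugating $(G_e,\mu)$ if necessary, we get $\lambda^N=\mu^N$ with $N\eqdef\nu N'$.

Choose a residue class $j_1$ modulo $N$ that meets $T'$ in a large set, and put $\Delta(z)\eqdef H_1(\lambda^{-j_1}z)-H_2(\mu^{-j_1}z)$. By \eqref{e.match}, $\re\Delta(\lambda^{-Nj})=0$ for a large set of $j$. If $\Delta\not\equiv0$, its leading term contradicts equidistribution. So $\Delta\equiv0$.
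\end{proof}

A rational map is \emph{special} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial $\pm T_d$. For such a map all non-atomic invariant measures have the same exponent, so $R$ is constant for large $s$. Hence maps satisfying~\eqref{e.gap}, and their iterates, are not special. We use three classical results.
\begin{itemize}
\item[(C)] A rational map with a periodic Poincar\'e function is special (Ritt~\cite{Ri}).
\item[(D)] If $X\circ h=F\circ X$, where $h$ is a polynomial and $F$ a rational map, both of degree at least $2$, and $X$ is a transcendental meromorphic function on $\bC$, then $F$ is a Latt\`es map (Eremenko~\cite{Er}, see also~\cite{BE}).
\item[(E)] If $\Phi$ is meromorphic of positive order and $\pi$ is transcendental entire, then $\Phi\circ\pi$ has infinite order (Edrei and Fuchs~\cite{EF}).
\end{itemize}

\begin{lemma}\label{l.affine}
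Let $F$ be non-special. Then no Poincar\'e function of $F$ is invariant under an affine automorphism of $\bC$ other than the identity. No transition between Poincar\'e functions of $F$ is affine.
\end{lemma}

\begin{proof}
Suppose $\Phi\circ T=\Phi$ with $T$ affine and not the identity. Then $T(0)\ne0$, as $\Phi$ is injective near $0$. By the functional equation $\Phi$ is also invariant under $T_1(z)\eqdef\lambda T(z/\lambda)$. But $T_1\circ T^{-1}$ is a nontrivial translation, contradicting (C).

If $\Phi_2\circ u=\Phi_1$ with $u$ affine, then $\Phi_2(\lambda_2u(z))=\Phi_1(\lambda_1z)=\Phi_2(u(\lambda_1z))$. By the first part $\lambda_2u(z)=u(\lambda_1z)$. So $u(0)=0$, and $u$ is not a transition.
\end{proof}

The pressure sees a transition only up to an affine map. The next proposition shows that this is enough.

\begin{proposition}\label{p.germ}
Let $F$ and $G$ be non-special rational maps of degree at least $2$. Let $\Phi_1,\Phi_2$ be Poincar\'e functions of $F$ with multipliers $\lambda,\lambda_2$, where $|\lambda|=|\lambda_2|$. Let $\Psi_1,\Psi_2$ be Poincar\'e functions of $G$ with multipliers $\lambda,\mu_2$. Suppose that $u$ is a transition from $\Phi_1$ to $\Phi_2$, and that $\Psi_2\circ A\circ u=\Psi_1$ for an affine automorphism $A$. Then there are non-constant rational maps $h,X,Y$ with
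\[
 X\circ h=F\circ X\quad\text{ and }\quad Y\circ h=G\circ Y.
\]
Moreover, $A(0)=0$.
\end{proposition}

\begin{proof}
Consider the holomorphic curves $c_1\eqdef(\Phi_1,\Psi_1)$ and $c_2\eqdef(\Phi_2,\Psi_2\circ A)$ from $\bC$ to $\oC\times\oC$. We have $c_2\circ u=c_1$ near $0$. Let $S$ be the Riemann surface of the complete analytic continuation of their common germ, including ramified elements. In other words, $S$ is the component containing this germ in the space of irreducible germs of analytic curves in $\oC\times\oC$. Let $(X,Y)\colon S\to\oC\times\oC$ be the natural map.

The curves lift to holomorphic maps $\pi_1,\pi_2\colon\bC\to S$, with $\pi_2\circ u=\pi_1$ near $0$. The map $F\times G$ sends germs of curves to germs of curves and fixes the germ of $c_1$ at $0$. So it induces a holomorphic map $h\colon S\to S$ with
\[
 X\circ h=F\circ X,\qquad Y\circ h=G\circ Y,\qquad h(\pi_1(z))=\pi_1(\lambda z).
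\]
Each fiber of $h$ has at most $\deg F\deg G$ points. The map $\pi_1$ is injective near $0$, so it linearizes $h$ at a repelling fixed point.

Since $\pi_1$ is non-constant, $S$ is $\oC$, $\bC$, $\bC\setminus\{0\}$ or a torus. In the last two cases $h$ is a monomial or an affine map of the torus. Then $\pi_1$ is periodic, and so is $\Phi_1=X\circ\pi_1$, contradicting (C). If $S=\oC$, then $h,X,Y$ are rational. If $S=\bC$, then $h$ is a polynomial, and when $\deg h\ge2$ the functions $X$ and $Y$ are rational by (D).

It remains to exclude the case $S=\bC$, $\deg h=1$. Here $\pi_1$ is affine, and we may take it to be the identity. Then $\Phi_2=\Phi_1\circ\pi_2$, where $\pi_2$ is entire and $\pi_2\circ u$ is the identity. The Nevanlinna characteristics satisfy $T(|\lambda|r,\Phi_i)=\deg F\cdot T(r,\Phi_i)+O(1)$. So both $\Phi_i$ have order $\log\deg F/\log|\lambda|$. By (E) the map $\pi_2$ is a polynomial, and equality of the orders forces its degree to be $1$. Thus $u$ is affine, contradicting Lemma~\ref{l.affine}.

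For the last assertion consider the functions $\pi^{(j)}(z)\eqdef h^j(\pi_2(\lambda_2^{-j}z))$, $j\ge0$. They satisfy
\[
 X\circ\pi^{(j)}=\Phi_2,\qquad Y\circ\pi^{(j)}=\Psi_2\circ A_j,\qquad\text{where }A_j(z)\eqdef\mu_2^jA(\lambda_2^{-j}z).
\]
At most $\deg X$ meromorphic functions $\pi$ satisfy $X\circ\pi=\Phi_2$. So $\Psi_2\circ A_j=\Psi_2\circ A_{j'}$ for some $j\ne j'$. By Lemma~\ref{l.affine} we get $A_j=A_{j'}$, and evaluating at $0$ gives $A(0)=0$.
\end{proof}

\section{Random rational maps}\label{sec:random}

A random map of large degree $d$ has derivative of order $\sqrt d$ at a typical point. Its derivative reaches order $d$ only on a few tiny discs, where a zero and a pole nearly collide and the map is close to a M\"obius map. We show that this structure implies the Peierls condition.

For a M\"obius map $M$ let $M^\#\eqdef|M'|/(1+|M|^2)$, where $M'$ is the usual derivative, and let $\|M\|\eqdef\max_{\bC}M^\#$. Consider a tuple $(x_i,M_i)_{i=1}^k$ of distinct points and M\"obius maps, with $M_i(\infty)\ne x_j$ for all $i,j$. Give the edges of the complete directed graph on $\{1,\dots,k\}$, loops included, the weights
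\[
 W_{ij}\eqdef M_i^\#\big(M_i^{-1}(x_j)\big).
\]
Let $m$ be the largest geometric mean of the weights along a simple cycle. We call the tuple \emph{generic} if only one simple cycle attains $m$. This is an open condition.

\begin{lemma}\label{l.bubbles}
Let $(x_i,M_i)_{i=1}^k$ be generic, and let $\delta>0$ satisfy
\begin{equation}\label{e.delta}
 \delta\prod_{i=1}^k\max\{1,\|M_i\|/m\}<m .
\end{equation}
Let $f_n$ be rational maps of degree at least $2$, let $T_n\to\infty$, and let $\iota_{i,n}$ be rotations with $\iota_{i,n}(0)\to x_i$. Suppose that $f_n(\iota_{i,n}(w/T_n))\to M_i(w)$ locally uniformly on $\bC$. Suppose also that, for some $L$, we have $|f_n'|\le\delta T_n$ outside the discs $\Delta_i\eqdef\iota_{i,n}(\{|z|<L/T_n\})$. Then $f_n$ satisfies the Peierls condition for all large $n$.
\end{lemma}

\begin{proof}
Increase $L$ so that $|M_i^{-1}(x_j)|<L$ for all $i,j$. Give a point $x$ the label $\ell(x)\eqdef i$ if $x\in\Delta_i$, and $\ell(x)\eqdef0$ if it lies in no $\Delta_i$. Add the vertex $0$ to the graph, with $W_{0j}\eqdef\delta$ for $j\ge0$ and $W_{i0}\eqdef\|M_i\|$ for $i\ge1$. Then, uniformly in $x$,
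\[
 |f_n'(x)|\le(1+o(1))\,T_n\,W_{\ell(x)\,\ell(f_n(x))}.
\]
By \eqref{e.delta} every simple cycle through $0$ has mean less than $m$. So the optimal cycle $C$ is still unique. It remains optimal if all weights off $C$ are multiplied by $e^{3\gamma}$, for some $\gamma>0$. With these new weights let $V_j$ be the largest sum of $\log(W/m)$ along a path ending at $j$. For the original weights we then have
\[
 \log W_{ij}\le\log m+V_j-V_i-3\gamma\ \text{ off }C,\qquad
 \log W_{ij}=\log m+V_j-V_i\ \text{ on }C .
\]

For large $n$ and each edge $(i,j)$ of $C$, the set $\Delta_i\cap f_n^{-1}(\Delta_j)$ is the image of $\Delta_j$ under an inverse branch with derivative $O(1/T_n)$. So $f_n$ has a repelling cycle $A_n$ following $C$, with exponent $\chi_n=\log(T_nm)+o(1)$. Change $V$ by $o(1)$ so that the function
\[
 \varphi(x)\eqdef\log|f_n'(x)|-\chi_n-V_{\ell(f_n(x))}+V_{\ell(x)}
\]
vanishes on $A_n$. If the step from $x$ to $f_n(x)$ is off $C$, then $\varphi(x)\le-2\gamma$. If the next $q\ge1$ steps from $x$ are on $C$, then $x$ is within $(C'/T_n)^q$ of $A_n$ in the coordinate $w$, so $|\varphi(x)|\le(C''/T_n)^q$. Hence for large $n$ each run of steps on $C$ contributes at most $\gamma$ to a Birkhoff sum of $\varphi$. If $N'$ of the first $N$ steps from $x$ are off $C$, there are at most $N'+1$ runs, and so
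\[
 \log|(f_n^N)'(x)|\le N\chi_n-\gamma N'+O(1).
\]
Thus $\chi_n$ is the maximal exponent of $f_n$. Given a neighborhood $U$ of $A_n$, there is $q$ such that every point followed by $q$ steps on $C$ lies in $U$. So at most $q(N'+1)$ of the first $N$ points lie outside $U$, and \eqref{e.peierls} follows.
\end{proof}

\begin{proposition}\label{p.random}
The $m_d$-measure of the set of maps that fail the Peierls condition tends to $0$ as $d\to\infty$. For every $d\ge2$ the condition holds on a nonempty open subset of $\Rat_d$.
\end{proposition}

\begin{proof}
For the second assertion fix $g_0$ of degree $d-1$ with $g_0(0)\ne0,\infty$. The maps $g+\e/(z-a)$, with $g$ near $g_0$ and with $a$ and $\e\ne0$ small, form an open subset of $\Rat_d$. Take any sequence of them with $(g,a,\e)\to(g_0,0,0)$. A subsequence satisfies the hypotheses of Lemma~\ref{l.bubbles} with $k=1$, $T_n=1/|\e|$, $x_1=0$, $M_1(w)=g_0(0)+e^{i\vartheta}/w$ and $\delta=O(L^{-2})$. So all these maps satisfy the Peierls condition once $(g,a,\e)$ is close enough to $(g_0,0,0)$.

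We turn to the first assertion.

\smallskip\noindent
\textbf{1) Local form.} The Gaussian polynomial in \eqref{e.kostlan} has an $SU(2)$-invariant law. So $f\circ\iota_x$ has the form~\eqref{e.kostlan}, with coefficients $a_k(x)$ that are independent standard Gaussians for each $x$. Put $A_x\eqdef\sqrt d\,a_0(x)$, $B_x\eqdef a_1(x)$ and $M_x(w)\eqdef[A_x+B_xw]$. Let $\cN$ be a maximal $1/d$-separated subset of $\oC$. With probability tending to $1$, $|a_k(x)|\le\log d$ for all $k$ and all $x\in\cN$. We assume this from now on. Then, for $x\in\cN$ and bounded $w$,
\begin{equation}\label{e.local}
 f(\iota_x(w/d))=\big[A_x+B_xw+O(d^{-1/2}\log d)\big].
\end{equation}
The map $[v(w)]$ has spherical derivative $|v\wedge v'|/|v|^2\le|v'|/|v|$. Call $x\in\cN$ \emph{$K$-low} if $|A_x|\le K(1+|B_x|)$. By~\eqref{e.local}, if $|f'|\ge\delta d$ at a point within $1/d$ of $x\in\cN$, then $x$ is $K(\delta)$-low, where $K(\delta)\eqdef2+2/\delta$. If $\hat y$ is a unit vector representing $y\in\oC$, the same formula gives
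\begin{equation}\label{e.weight}
 M_x^\#(M_x^{-1}(y))=|\hat y\wedge B_x|^2/|A_x\wedge B_x| .
\end{equation}

\smallskip\noindent
\textbf{2) Gaussian estimates.} Let $x,y$ be at distance $r$. The correlation between corresponding coordinates of $a_0(x)$ and $a_0(y)$ has modulus $\cos^dr$. Bounding the joint density by its value at $0$ gives
\begin{equation}\label{e.pair}
 \operatorname{Prob}\big(|A_x|\le K,\ |A_y|\le K\big)\le CK^8d^{-4}\min\{1,dr^2\}^{-2}.
\end{equation}
The covariances between $(a_0,a_1)(x)$ and $(a_0,a_1)(y)$ are $O(d\cos^{d-2}r)$. Call points \emph{distant} if their mutual distances are at least $d^{-1/3}$. For a fixed number $k$ of distant points $x_i$, the covariance matrix of the vectors $(a_0,a_1)(x_i)$ tends uniformly to the identity. In particular the joint density of the pairs $(A_{x_i},B_{x_i})$ is at most
\begin{equation}\label{e.density}
 C_k\,d^{-2k}\exp\Big(-\sum_i|B_i|^2/2\Big).
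\end{equation}

\smallskip\noindent
\textbf{3) The low points.} We claim that for all $K$ and $\e>0$ there are $N$, $L$ and compact sets $\Omega_k\subset(\oC\times\bC^4)^k$, $k\le N$, with the following properties. Each element $(x_i,A_i,B_i)_i$ of $\Omega_k$ defines a generic tuple $(x_i,[A_i+B_iw])_i$. For large $d$, with probability at least $1-\e$:
\begin{itemize}
\item there are at most $N$ points that are $K$-low;
\item any two of them are distant or within $L/d$ of each other;
\item any $k$ distant ones satisfy $(x_i,A_{x_i},B_{x_i})_i\in\Omega_k$.
\end{itemize}
Since $\card\cN\asymp d^2$, the estimate \eqref{e.density} shows that the expected number of $K$-low points is bounded. It also shows that the expected number of those with $|B_x|>K'$ is small for large $K'$. By~\eqref{e.pair}, the expected number of pairs of the remaining ones at distance between $L/d$ and $d^{-1/3}$ is $O(L^{-2}+d^{-2/3})$. This gives the first two properties.

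For the third, let $\nu$ be the product of area on $\oC$ and the finite measure $e^{-|B|^2/2}\,dA\,dB$ on $\{|A|\le K(1+|B|)\}$. By~\eqref{e.density}, the expected number of distant $k$-tuples of $K$-low points with data in a given closed set $F$ has upper limit at most $C\nu^k(F)$. So it suffices to see that almost every tuple is generic. By \eqref{e.weight} the ratio of the means along two different simple cycles is real analytic on a connected open set of full measure. It is not constant, since one cycle contains an edge that the other does not, and the weight of that edge alone can be made to tend to zero. The claim follows.

\smallskip\noindent
\textbf{4) A loop of definite weight.} Given $K_0\ge1$, call $x\in\cN$ \emph{good} if $|A_x|\le K_0$, $|B_x|\le2$ and $|\hat x\wedge B_x|\ge1$. By \eqref{e.weight} the loop at a good point has weight at least $m_0\eqdef1/(2K_0)$. Let $S$ count the good points in a maximal $K_0/d$-separated subset of $\cN$. Its expectation is $\mathbb ES\asymp(d/K_0)^2K_0^4d^{-2}=K_0^2$. Distant pairs contribute at most $(1+o(1))(\mathbb ES)^2$ to $\mathbb ES^2$. By \eqref{e.pair} the other pairs of distinct points contribute $O(K_0^2)+o(1)$. So by Chebyshev's inequality a good point exists with probability at least $1-O(K_0^{-2})-o(1)$.

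\smallskip\noindent
\textbf{5) Conclusion.} Fix $\e>0$, and choose $K_0$ so that for large $d$ a good point exists with probability at least $1-\e$. Apply step 3 with $K=K(m_0/2)$. Let $N_1$ be the resulting bound on the number of low points, and let $T\ge m_0$ bound $\|M\|$ on the resulting set $\Omega_1$. Choose $\delta<m_0(m_0/T)^{N_1}$, and apply step 3 again with $K=\max\{K(\delta),K_0\}$. All these events hold together with probability at least $1-3\e-o(1)$. We show that for large $d$ they imply the Peierls condition.

If not, take a sequence of counterexamples with $d\to\infty$. For each of them the $K$-low points form clusters of diameter at most $L/d$, and points of different clusters are distant. Choose one point in each cluster, including a good point. Along a subsequence the chosen data converge to a generic tuple $(x_i,M_i)$, and $m\ge m_0$. By step 1, $|f'|\le\delta d$ at distance more than $(L+1)/d$ from the chosen points.

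If $\|M_i\|>m_0$, then by \eqref{e.local} there is a point within $O(1/d)$ of the $i$-th cluster where $|f'|=(\|M_i\|+o(1))d$. The nearest point of $\cN$ is $K(m_0/2)$-low. So there are at most $N_1$ such indices $i$, and each has $\|M_i\|\le T$. Hence \eqref{e.delta} holds, and Lemma~\ref{l.bubbles} with $T_n=d$ gives a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:final}

\subsection{From the spectrum to the pressure}\label{sec:final-1}

Let $\widetilde P$ and $\widetilde\alpha^+$ be defined like $P$ and $\alpha^+$, using only non-atomic measures, and let $\alpha^-\eqdef\inf_\mu\chi(\mu)$. By~\cite[Theorem~1]{GPRR},
\[
 \alpha\dim_{\rm H}\cL(\alpha)=\inf_{t\in\mathbb R}\big(\widetilde P(t)+t\alpha\big)
 \quad\text{ for }\alpha\in[\alpha^-,\widetilde\alpha^+]\setminus\{0\},
\]
while $\cL(\alpha)$ is empty for $0<\alpha<\alpha^-$ and is contained in $\Sigma$ for $\alpha>\widetilde\alpha^+$. The largest $\alpha$ with $\cL(\alpha)\ne\emptyset$ is $\alpha^+$. For $t<0$ we have $P(t)=\max\{\widetilde P(t),-t\alpha^+\}$, see~\cite{MS}. So Legendre duality gives
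\begin{equation}\label{e.legendre}
 P(t)=\sup_{\alpha>0}\,\alpha\big(\dim_{\rm H}\cL(\alpha)-t\big)\quad\text{ for }t<0 .
\end{equation}

\subsection{Maps with the same spectrum}\label{sec:final-2}

\begin{proof}[Proof of Theorem~\ref{main2}]
By \eqref{e.legendre} we may assume $P_g(-s)=P_f(-s)$ for large $s$. Since $\alpha^+=\lim_{s\to\infty}P(-s)/s$, the two maps have the same maximal exponent and the same function $R$. By Proposition~\ref{p.peierls}, $f$ satisfies~\eqref{e.gap}. Hence so does $g$, and by the same proposition both Aubry sets are finite.

Passing to the $n$-th iterate multiplies $R$ by $n$ and does not enlarge the Aubry set. So we may assume that both Aubry sets consist of fixed points. Their multipliers all have the same modulus, and those of $f$ have argument outside $\pi\bQ$.

Apply Proposition~\ref{p.expansion} to $f$ and to $g$. The number $\beta$ and the exponents below $2\beta$ are the same for both. By Lemma~\ref{l.affine}, none of the germs $\log(u_e'(z_ez)/u_e'(0))$ vanishes identically. Fix one of these germs for $f$ and apply Lemma~\ref{l.match} to it and to the germs of $g$. Conjugating a germ and its multiplier amounts to replacing $g$ by $\bar g$. After this replacement, if it is needed, we obtain a transition $u$ from $\Phi_1$ to $\Phi_2$ for $f$ and a transition $v$ from $\Psi_1$ to $\Psi_2$ for $g$. The multipliers $\lambda$ of $\Phi_1$ and $\mu$ of $\Psi_1$ satisfy $\lambda^N=\mu^N$, and
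\begin{equation}\label{e.germs}
 u'(z_0z^l)/u'(0)=v'(w_0z^k)/v'(0)
\end{equation}
with $k,l$ coprime and $z_0,w_0\ne0$.

We show that $k=l=1$. Suppose $k>1$, and let $\omega\ne1$ be a $k$-th root of unity. As $l$ is prime to $k$, equation \eqref{e.germs} gives $u'(\omega z)=u'(z)$. So $u(\omega z)=A(u(z))$ with $A(w)=\omega w+(1-\omega)u(0)$, and therefore $\Phi_2(A(u(z)))=\Phi_1(\omega z)$. Proposition~\ref{p.germ} applies with $F=G=f$ and with the Poincar\'e functions $\Phi_1(\omega z)$ and $\Phi_2$ for $G$. It gives $A(0)=0$, contradicting $u(0)\ne0$. The same argument for $g$ shows that $l=1$.

Integrating \eqref{e.germs} now gives $v(w_0z/z_0)=A(u(z))$ for an affine automorphism $A$. So $\Psi_2(A(u(z)))=\Psi_1(w_0z/z_0)$. Proposition~\ref{p.germ} with $F=f^N$ and $G=g^N$ yields~\eqref{e.semi}.

Conversely, assume~\eqref{e.semi}. The map $X$ sends the non-atomic invariant measures on the Julia set of $h$ onto those of $f^n$. It preserves entropy because it is finite-to-one. It preserves exponents because $\log|h'|$ and $\log|(f^n)'|\circ X$ differ by the coboundary of $\log|X'|$. So $n\widetilde P_f=\widetilde P_h$, and likewise $n\widetilde P_g=\widetilde P_h$. For non-exceptional maps $P=\widetilde P$ by \cite[Proposition~1]{GPRR}, and this function determines the spectrum by \cite[Theorem~1]{GPRR}.
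\end{proof}

\subsection{Generic maps}\label{sec:final-3}

By Pakovich~\cite[Theorems 1.1, 1.3, 1.4 and 1.6]{Pa}, for $d\ge4$ every $f$ in a nonempty Zariski open subset of $\Rat_d$ has the following properties. All maps in the list are non-constant and rational.
\begin{itemize}
\item[(P1)] If $f^l=Y'\circ Y$, then $Y=\nu\circ f^j$ for some $j\ge0$ and some M\"obius map $\nu$.
\item[(P2)] A map that commutes with $f^n$ for some $n\ge1$ equals $f^j$ for some $j\ge0$.
\item[(P3)] If $X\circ h=f^n\circ X$, then $h$ is M\"obius conjugate to $f^n$.
\item[(P4)] An irreducible curve in $\oC\times\oC$ that is periodic under $f\times f$ is a vertical line, a horizontal line, or a graph $y=f^j(x)$ or $x=f^j(y)$ with $j\ge0$.
\end{itemize}

\begin{proposition}\label{p.generic}
For $d\ge4$, almost every map in $\Rat_d$ that satisfies the Peierls condition is spectrally rigid.
\end{proposition}

\begin{proof}
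An exceptional map has a preperiodic critical point, so the exceptional maps form a null set. The multiplier of a repelling cycle is locally a non-constant holomorphic function on $\Rat_d$. Otherwise some $\lambda\ne0$ would be a multiplier of a fixed point of $f^n$ for all $f$ in an open set, hence for all $f\in\Rat_d$, and this fails for $z^d+c$ with $c$ large. So for almost every $f$ no repelling cycle has a multiplier with argument in $\pi\bQ$. We may thus assume that $f$ satisfies the hypotheses of Theorem~\ref{main2} and (P1)--(P4).

Let $g$ have the same spectrum as $f$. After possibly replacing $g$ by $\bar g$ we have~\eqref{e.semi}, and by (P3) we may take $h=f^n$. So $Y\circ f^n=g^n\circ Y$. The curve $\{Y(x)=Y(y)\}$ is mapped into itself by $f^n\times f^n$ and contains no vertical or horizontal line. Each of its components is eventually mapped onto a periodic component. By (P4) that component is the diagonal, because $Y\circ f^j=Y$ forces $j=0$.

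Hence some iterate $f^l$ is constant on the fibers of $Y$, that is, $f^l=Y'\circ Y$ with $Y'$ rational. By (P1), $Y=\nu\circ f^j$. It follows that $\nu^{-1}\circ g^n\circ\nu=f^n$. So $\nu^{-1}\circ g\circ\nu$ has degree $d$ and commutes with $f^n$. By (P2) it equals $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The measure $m_d$ is absolutely continuous. So both assertions follow from Propositions~\ref{p.random} and~\ref{p.generic}.
\end{proof}

\end{document}
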